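\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\KH}{\operatorname{KH}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\cd}{\operatorname{cd}}

\begin{document}

\title[Kato's Hasse principle over PAC fields]{Kato's Hasse principle over pseudo algebraically closed fields}
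\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kato conjectured, and Kerz and Saito proved, a cohomological Hasse principle for smooth projective varieties over finite fields. We determine the perfect ground fields over which this principle holds, for coefficients prime to the characteristic: it holds in all dimensions as soon as it holds for curves. In particular, it holds over every pseudo algebraically closed field. The proof does not use weights. As applications, we extend Suslin's rigidity theorem to pseudo algebraically closed fields, and we show that every unramified class of top degree on a smooth complex projective variety is annihilated by a nonzero class of degree one on a suitable curve. This yields torsion of any order in the Griffiths groups of threefolds with torsion-free cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ over a field $k$ and let $n$ be invertible in $k$. Kato \cite{Kat86} introduced the complex
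\begin{equation}\label{eq:kato}
\bigoplus_{x\in X_{(d)}}H^{d+1}(\kappa(x),\mu_n^{\otimes d})\to\dots\to\bigoplus_{x\in X_{(1)}}H^{2}(\kappa(x),\mu_n)\to\bigoplus_{x\in X_{(0)}}H^{1}(\kappa(x),\Z/n),
\end{equation}
where $X_{(a)}$ is the set of points of dimension $a$. Its homology at the term indexed by $X_{(a)}$ is denoted by $\KH_a(X,\Z/n)$. If $k$ has cohomological dimension at most one, these groups form the top row of Schreieder's refined unramified cohomology:
$$
\KH_{d-j}(X,\Z/n)\simeq H^{d+1+j}_{j,nr}(X,\mu_n^{\otimes d}),
$$
see \cite[\S 1.3]{Sch23}.

For finite $k$, Kato conjectured that $\KH_a(X,\Z/n)=0$ for $a\geq1$. For curves this is the Hasse principle for the Brauer group of a global function field. After work in \cite{CTSS83,Kat86,CT93,Jan16,JS09}, the conjecture was proved by Kerz and Saito \cite{KeSa12}. Their proof rests on Deligne's theorem on the weights of Frobenius. We show that the only property of finite fields that matters is the existence of zero-cycles of degree one, and that this property is also necessary.

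\subsection{The Hasse principle}

\begin{theorem}\label{thm:main}
Let $k$ be a perfect field and let $\ell$ be a prime invertible in $k$. The following are equivalent.
\begin{enumerate}
\item Every geometrically integral variety over a finite extension $k'$ of $k$ has a closed point whose degree over $k'$ is prime to $\ell$.
\item $\Br(C)[\ell]=0$ for every smooth projective curve $C$ over a finite extension of $k$.
\item $\KH_a(X,\Z/\ell^r)=0$ for every smooth projective $k$-variety $X$ and all $a,r\geq1$.
\end{enumerate}
\end{theorem}

Finite fields satisfy (1) by the Lang--Weil estimate, so the theorem contains the result of Kerz and Saito. Another class of examples is given by the \emph{pseudo algebraically closed} (PAC) fields, over which every geometrically integral variety has a rational point. These include all pseudofinite fields and the fixed field of almost every automorphism of $\overline\Q$. Every field has a regular PAC extension.

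\begin{corollary}\label{cor:PAC}
Let $X$ be a smooth projective variety of dimension $d$ over a PAC field $F$ and let $n$ be invertible in $F$. Then $\KH_a(X,\Z/n)=0$ for all $a\geq1$, and the cycle map
$$
\CH^d(X,j;\Z/n)\longrightarrow H^{2d-j}(X,\mu_n^{\otimes d})
$$
is an isomorphism for all $j\geq0$. In particular, $\CH_0(X)/n\simeq H^{2d}(X,\mu_n^{\otimes d})$.
\end{corollary}

The case of curves is due to Efrat \cite{Efr01}. A weight argument is not available in general, because $F$ may contain an algebraically closed field over which $X$ is defined.

\subsection{Rigidity}

The above result on zero-cycles has a consequence for cycles of any dimension. We denote the absolute Galois group of a field $F$ by $G_F$.

\begin{theorem}\label{thm:rigidity}
Let $F\subset F'$ be perfect PAC fields such that $G_{F'}\to G_F$ is an isomorphism. Let $X$ be a smooth $F$-variety and let $n$ be invertible in $F$. Then base change to $F'$ induces isomorphisms on the groups
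$$
\CH^i(X)/n,\qquad \CH^i(X,j;\Z/n)\qquad\text{and}\qquad H^i_{j,nr}(X,\mu_n^{\otimes m})
$$
for all $i$, $j$ and $m$.
\end{theorem}

When the Galois groups are trivial, this is the rigidity theorem of Suslin \cite{Sus83}, in the form given to it for cycles by Lecomte \cite{Lec86} and Jannsen \cite{Jan15}.

\subsection{Complex varieties}

A nonzero unramified class on a complex variety stays nonzero after exterior product with a suitable class of degree one on a very general elliptic curve. This goes back to Gabber \cite[Appendix]{CT02}, see also \cite{Schoe00,CT19}, and it is used in \cite{Sch23} to construct non-algebraic integral Hodge classes. In top degree, special curves behave in the opposite way.

\begin{theorem}\label{thm:product}
Let $k$ be algebraically closed and let $n$ be invertible in $k$. Let $X$ be a smooth projective variety of dimension $d\geq1$, let $A\subset H^d_{nr}(X,\Z/n)$ be a finite subgroup and let $C_0$ be a smooth projective curve. Then there is a finite morphism $f:C\to C_0$ of smooth projective curves such that $f^*$ is injective on $H^1(C_0,\Z/n)$ and
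$$
\alpha\times f^*\chi=0\in H^{d+1}_{nr}(X\times C,\Z/n)\quad\text{for all }\alpha\in A,\ \chi\in H^1(C_0,\Z/n).
$$
\end{theorem}

For surfaces, this is an existence theorem for torsion cycles.

\begin{corollary}\label{cor:griffiths}
Let $S\subset\CP^3_\C$ be a very general surface of degree at least five. For all $n,r\geq1$ there is a smooth projective curve $C$ such that $\Griff^2(S\times C)$ contains a subgroup $(\Z/n)^r$ on which the transcendental Abel--Jacobi map is injective.
\end{corollary}

Thus the finite groups in \cite[Corollary 1.2]{Sch23} can be arbitrarily large for threefolds with torsion-free cohomology. Other constructions of torsion in Griffiths groups are given in \cite{Schoe92,Tot97,Sch20,Ale23}. The last two produce infinite torsion, in codimension at least three.

\subsection{Method and comparison to earlier work}

Over an algebraically closed field, we call a cohomology class of a function field \emph{tubular} if it is annihilated by a nonzero character of some extension of the ground field. The main step (Theorem \ref{thm:tubular}) shows that a class of top degree is tubular if its iterated residues at points vanish.

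The proof has two inputs. First, most of the cohomology of the complement of a generic hypersurface is spanned by differences $\sigma\beta-\beta$, where $\sigma$ is a monodromy operator. Second, such a difference is tubular if the residue of $\beta$ is tubular. The second input is a variant of Suslin's rigidity argument, with a surface in place of a curve as parameter space. Together they allow an induction on the dimension.

The name refers to Schnell's tube mapping \cite{Schn11}, which recovers rational primitive cohomology from the monodromy of hyperplane sections. Monodromy is combined with specialization to construct cycles in the work of Schoen \cite{Schoe98,Schoe99}. The passage from the top degree to all degrees in Section \ref{sec:proof} follows ideas of Jannsen--Saito \cite{JS09} and Kerz--Saito \cite{KeSa12}.

\begin{remark}
The vanishing results here are confined to the top row of refined unramified cohomology and to coefficients prime to the characteristic. We do not prove finiteness of the other rows over finite fields. The conjectures of Jannsen and Green, whose torsion versions are proved in \cite{Sch23}, are not touched either.
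\end{remark}

\section{Notation}\label{sec:notation}

A variety is an integral separated scheme of finite type over a field. It need not be geometrically integral. Cohomology is \'etale cohomology. We fix a prime $\ell$ that is invertible in all fields considered and put $\Lambda:=\Z/\ell$. In Sections \ref{sec:curves}--\ref{subsec:all}, all fields contain the $\ell$-th roots of unity, and we omit the coefficients $\Lambda$ as well as Tate twists.

We use the following facts on PAC fields, see \cite[Chapters 11 and 13]{FJ08}. Algebraic extensions of PAC fields are PAC. A PAC field is infinite and has cohomological dimension at most one. Every field has a regular PAC extension. Passing to the perfect closure, every field $L$ embeds in a perfect PAC field $F$ such that $H^1(L)\to H^1(F)$ is injective.

If $U$ is affine of dimension $d$ over a perfect PAC field $F$, then Artin vanishing and the Hochschild--Serre spectral sequence give
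\begin{equation}\label{eq:HS}
H^{d+1}(U)=H^1(F,H^d(U_{\bar F}))\qquad\text{and}\qquad H^{d+2}(U)=0.
\end{equation}

The complex \eqref{eq:kato} is defined for any separated scheme of finite type over a field. Kato homology has proper pushforwards and a long exact localization sequence. If $X$ is smooth of dimension $d$, then $\KH_a(X)=H^{d-a}_{\rm Zar}(X,\mathcal H^{d+1})$ by \cite{BO74}, and so $\KH_d(X)=H^{d+1}_{nr}(X)$. A proper surjective generically finite morphism $f$ between smooth varieties induces a pullback $f^*$ that commutes with restriction to open subsets and satisfies $f_*f^*=\deg f$, see \cite[\S12]{Ros96} and \cite[\S4]{KeSa12}. If the ground field $k$ has $\cd_\ell k\leq1$, the coniveau spectral sequence gives
\begin{equation}\label{eq:KH0}
\KH_0(X)=H^{2d+1}(X)=H^1(k,H^{2d}(X_{\bar k})).
\end{equation}

We abbreviate ``strict normal crossing'' to snc. Gabber's theorem \cite[Expos\'e X, Th\'eor\`eme 2.1]{ILO14} will be used in the following form. For a projective variety $X$ over a perfect field and a closed subset $Z\subsetneq X$, there is a smooth projective variety $X'$ and a generically finite morphism $X'\to X$ of degree prime to $\ell$ such that the preimage of $Z$ is contained in an snc divisor.

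\section{Warm-up: the case of curves}\label{sec:curves}

The following twisting argument is standard in field arithmetic.

\begin{lemma}\label{lem:twist}
Let $T$ be a smooth geometrically integral variety over a PAC field $F$. Let $N\subset H^1(T)$ be a finite subgroup that injects into $H^1(T_{\bar F})$ and let $\rho:N\to H^1(F)$ be a homomorphism. Then there is a point $t\in T(F)$ with $\psi(t)=\rho(\psi)$ for all $\psi\in N$.
\end{lemma}

\begin{proof}
Let $\psi_1,\dots,\psi_r$ be a basis of $N$. The classes $\psi_i-\rho(\psi_i)$ define a $\Lambda^r$-torsor over $T$. It is smooth and geometrically connected, so it has an $F$-point. Let $t$ be the image of that point.
\end{proof}

Let $C$ be a smooth projective geometrically connected curve over a field $L$, with Jacobian $J$. For $P,Q\in C(L)$, let $\kappa(P,Q)\in H^1(L,J[\ell])$ be the class of the torsor $\{D\in J\mid \ell D=P-Q\}$. The pullback of multiplication by $\ell$ on $J$ is geometrically the maximal abelian \'etale cover of $C$ of exponent $\ell$. This gives a perfect pairing $J[\ell]\times H^1(C_{\bar L})\to\Lambda$ with
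\begin{equation}\label{eq:kummer}
\langle\kappa(P,Q),\psi\rangle=\psi(P)-\psi(Q)\in H^1(L)\qquad\text{for all }\psi\in H^1(C).
\end{equation}

Suppose now that $C$ is defined over an algebraically closed subfield of a PAC field $F$, and let $b\in H^1(C)\simeq J[\ell]$ and $\chi\in H^1(F)$. The kernel of $H^2(C_F)\to H^2(C_{\bar F})$ is $H^1(F,J[\ell])$. Hence \eqref{eq:kummer} shows for $P,Q\in C(F)$ that
\begin{equation}\label{eq:curve}
\psi(P)-\psi(Q)=\langle b,\psi\rangle\chi\ \text{ for all }\psi\in H^1(C)\quad\Longrightarrow\quad \chi\cup b=\pm([P]-[Q])
\end{equation}
in $H^2(C_F)$. Such points exist by Lemma \ref{lem:twist}, and so $\chi\cup b$ vanishes at the generic point. Our aim is the analogous statement in any dimension.

\section{Zero-cycles on surfaces}

\begin{proposition}\label{prop:surface}
Let $S$ be a smooth projective surface over an algebraically closed field $k$ and let $F\supset k$ be a perfect PAC field. Let $P,Q\in S(F)$ satisfy $\psi(P)=\psi(Q)$ for all $\psi\in H^1(S)$. Then $P-Q$ is divisible by $\ell$ in $\CH_0(S_F)$.
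\end{proposition}

We may assume that $P\neq Q$. Let $S'\to S_F$ be the blow-up of $P$ and $Q$, with exceptional curves $E_P$ and $E_Q$. Choose an ample line bundle $H$ on $S$ such that $H-E_P-E_Q$ and $H-2E_P-E_Q$ are very ample on $S'$, and such that the sections of $H$ that vanish at $Q$ generate $H\otimes\mathcal O/\mathfrak m_P^{\ell+1}$. Let $\CP$ be the linear system of curves in $|H|$ through $P$ and $Q$. Let $p:\mathcal C\to\CP$ be the universal curve and let $B\subset\CP$ be the locus of smooth members. The class $\kappa(P,Q)$ is defined in this family and gives $\kappa\in H^1(B,J[\ell])$.

Put $\pi:=\pi_1(B_{\bar F})$ and let $C$ be the fibre at a geometric base point. Let $\pi'\subset\pi$ be the kernel of the action on $J[\ell]$. Then $\kappa$ restricts to a $\pi$-equivariant homomorphism $\pi'\to J[\ell]$. Let $\Psi\subset H^1(C)$ be the annihilator of its image. By the weak Lefschetz theorem, $H^1(S)$ is also a subspace of $H^1(C)$.

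\begin{lemma}\label{lem:Psi}
We have $\Psi\subset H^1(S)$.
\end{lemma}

\begin{proof}
We work over $\bar F$. Since $\Psi$ is stable under $\pi$, it defines a local subsystem of $R^1p_*\Lambda$ on $B$.

\medskip
\noindent\textbf{Step 1.} A degeneration with a node at $P$.
\smallskip

By Bertini's theorem on $S'$, there is a point $o\in\CP$ whose curve $C_o=\{f_0=0\}$ is integral, has an ordinary node at $P$ and is smooth elsewhere. Trivialize $H$ near $P$ and choose formal coordinates with $f_0=xy$. Choose sections $f_1,f_2$ of $H$ that vanish at $Q$ and satisfy $f_1\equiv x$ and $f_2\equiv y$ modulo $\mathfrak m_P^{\ell+1}$. Let $R:=\bar F[[t]]$, with fraction field $K$. Consider the curve $C_R$ given by $f:=f_0+tf_1+t^{\ell-1}f_2$. Near $P$,
$$
f=(x+t^{\ell-1})(y+t)-t^\ell+t\epsilon,\qquad\epsilon\in(x,y)^{\ell+1}.
$$
The equations $\partial_xf=\partial_yf=0$ have a unique solution in $tR\times tR$. It is congruent to $(-t^{\ell-1},-t)$ modulo $t^{\ell+1}$, so the value of $f$ there is $-t^\ell$ modulo $t^{\ell+1}$. Hence $C_K$ is smooth and the node has local equation $uv=t^\ell$.

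The special fibre of the minimal resolution of $C_R$ is a cycle of $\ell$ curves. The section $Q$ meets the strict transform of $C_o$, while $P$ meets an exceptional curve. Let $\mathcal J$ be the N\'eron model of the Jacobian $J$ of $C_K$. By \cite[\S\S9.5--9.6]{BLR90}, there is an exact sequence
$$
0\longrightarrow\mathcal J^0(R)\longrightarrow J(K)\longrightarrow\Z/\ell\longrightarrow0,
$$
and $P-Q$ has nonzero image in $\Z/\ell$. The group $\mathcal J^0(R)$ is $\ell$-divisible, and its $\ell$-torsion has order $\ell^{2g-1}$, where $g=\dim J$. It follows that $G_K$ acts trivially on $J[\ell]$, and that the homomorphism $\kappa:G_K\to J[\ell]$ is nonzero.

The subspace $H^1(C_o)=H^1(C_R)$ has codimension one in $H^1(C_{\bar K})$. Its elements vanish on the $R$-points $P$ and $Q$, so they annihilate $\kappa(G_K)$ by \eqref{eq:kummer}. Hence $H^1(C_o)$ is the annihilator of $\kappa(G_K)$. Since $G_K$ maps to $\pi'$, the stalk of $\Psi$ at $\bar K$ lies in $H^1(C_o)$.

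\medskip
\noindent\textbf{Step 2.} Extension over the discriminant.
\smallskip

Let $\CP_{(o)}$ be the strict henselization of $\CP$ at $o$. The scheme $B_{(o)}:=B\times_\CP\CP_{(o)}$ is connected and receives the above $K$-point. The group $H^1(C_o)=H^1(\mathcal C\times_\CP\CP_{(o)})$ defines a constant subsystem of $R^1p_*\Lambda$ on $B_{(o)}$. It contains $\Psi$ by Step 1. The complement $\Delta:=\CP\setminus B$ is the dual variety of $S'$, so it is irreducible, and it contains $o$. Thus $\Psi$ is unramified at the generic point of $\Delta$. By purity and the simple connectedness of $\CP$, the local system $\Psi$ is constant.

Let $\psi\in\Psi$. As $p$ has the section $Q$, the invariant class $\psi$ lifts uniquely to a class in $H^1(p^{-1}(B))$ that vanishes along $Q$. Over $B_{(o)}$, this lift is the restriction of a class on $\mathcal C\times_\CP\CP_{(o)}$, again by uniqueness. So it extends over the generic point of $\Delta$.

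Let $\mathcal C'\subset S'\times\CP$ be the universal hyperplane section. It is flat over $\CP$, and it agrees with $\mathcal C$ away from a subset of codimension two of $\CP$. By purity, $\psi$ extends to $\mathcal C'$. Since $\mathcal C'$ is a projective bundle over $S'$, we have $H^1(\mathcal C')=H^1(S)$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surface}]
Let $V$ be the kernel of the surjection $J[\ell]\to H^1(S)^\vee$ of local systems on $B$. By \eqref{eq:kummer} and the assumption on $P$ and $Q$, the image of $\kappa$ in $H^1(B,H^1(S)^\vee)$ vanishes. So the torsor $\{D\mid\ell D=P-Q\}$ contains a $V$-torsor $T\to B$. Lemma \ref{lem:Psi} gives $\kappa(\pi')=V$. Hence $\pi'$ acts transitively on the fibre of $T$, and $T$ is geometrically integral. An $F$-point of $T$ consists of a smooth curve $C\subset S_F$ through $P$ and $Q$ and a point $D\in J(F)=\Pic^0(C)$ with $\ell D=P-Q$. The proposition follows.
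\end{proof}

\section{Tubular classes}

In this section, $k$ is algebraically closed. For a function field $K/k$ and an extension $L/k$, we write $K_L$ for the fraction field of $K\otimes_kL$.

\subsection{Definition and simple consequences}

\begin{definition}
Let $U$ be a smooth $k$-variety with function field $K$. A class $\beta$ in $H^i(U)$ or $H^i(K)$ is tubular if there is a field extension $L/k$ and a nonzero class $\chi\in H^1(L)$ with $\chi\cup\beta=0$ in $H^{i+1}(K_L)$.
\end{definition}

By spreading out, a tubular class $\beta\in H^i(U)$ has a \emph{witness}. By this we mean a smooth affine $k$-variety $T$, a nonzero class $\chi_T\in H^1(T)$ and an open subset $W\subset U\times T$ that surjects onto $T$, such that $\chi_T\cup\beta=0$ in $H^{i+1}(W)$. By Bertini's irreducibility theorem \cite[Th\'eor\`eme 6.3]{Jou83}, $\chi_T$ stays nonzero on a general curve section of $T$. So we may assume that $T$ is a curve.

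\begin{lemma}\label{lem:basic}
If $\beta$ is tubular, then $\chi\cup\beta=0$ in $H^{i+1}(K_F)$ for every PAC field $F\supset k$ and every $\chi\in H^1(F)$. Tubular classes form a subgroup. If $\Omega\supset k$ is algebraically closed, then $\beta$ is tubular if and only if $\beta_\Omega$ is.
\end{lemma}

\begin{proof}
Choose a witness. By Lemma \ref{lem:twist} there is a point $t\in T(F)$ with $\chi_T(t)=\chi$, and $\chi\cup\beta$ vanishes on the fibre $W_t$. Every algebraically closed field lies in a PAC field $F$ with $H^1(F)\neq0$. So the first claim implies that sums and base changes of tubular classes are tubular. If $\beta_\Omega$ is tubular, then so is $\beta$ by definition.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $U$ be a smooth affine geometrically integral variety of dimension $d$ over a perfect PAC field $F$. Let $N\subset H^d(U_{\bar F})$ be a $G_F$-submodule that consists of tubular classes. Then the composition
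$$
H^1(F,N)\longrightarrow H^{d+1}(U)\longrightarrow H^{d+1}(F(U))
$$
is zero, where the first map is given by \eqref{eq:HS}.
\end{lemma}

\begin{proof}
Choose a basis $\beta_1,\dots,\beta_r$ of $N$ and a witness for each $\beta_i$. There is a finite extension $F'/F$ such that the $\beta_i$ lift to $H^d(U_{F'})$, and such that the witnesses and the relations $\chi_T\cup\beta_i=0$ are defined over $F'$. Every class in $H^1(F',N)$ has the form $\sum\chi_i\otimes\beta_i$. Its image vanishes over $F'(U)$, by Lemma \ref{lem:twist} as in the previous proof. Since $\cd F\leq1$, the corestriction $H^1(F',N)\to H^1(F,N)$ is surjective. The lemma follows because both maps commute with corestriction.
\end{proof}

\subsection{A rigidity lemma}

\begin{proposition}\label{prop:rigid}
Let $U$ be a smooth $k$-variety with function field $K$ and let $\Omega:=\overline{k(t)}$. Let $Y\subset U_\Omega$ be a smooth prime divisor and let $\beta\in H^i(U_\Omega\setminus Y)$ be a class whose residue $\partial\beta\in H^{i-1}(Y)$ is tubular. Then $\sigma\beta-\beta\in H^i(K_\Omega)$ is tubular for all $\sigma\in\Aut(\Omega/k(t))$.
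\end{proposition}

\begin{proof}
Choose a curve over $\Omega$ that is a witness for $\partial\beta$. All data descend to a finite extension $L_0\subset\Omega$ of $k(t)$. We obtain a regular extension $L/L_0$ of transcendence degree one and a class $\chi\in H^1(L)$ that is nonzero over the field $L\Omega:=L\otimes_{L_0}\Omega$, such that
$$
u:=\chi\cup\beta\in H^{i+1}(K_L)
$$
has trivial residue along every prime divisor of $U_L$.

\medskip
\noindent\textbf{Step 1.} We may assume that $L=k(S)$ for a smooth projective surface $S$ such that $u$ is unramified on $S_K$.
\smallskip

Let $B$ be the smooth projective $k$-curve with function field $L_0$ and let $S_0\to B$ be a smooth projective model of $L$. A prime divisor of $(S_0)_K$ either is the base change of a curve on $S_0$, or corresponds to a prime divisor of $U_L$. So $u$ ramifies only along finitely many curves on $S_0$. After blowing up, these lie in an snc divisor $\sum\Sigma_a$.

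We apply Kawamata's covering construction, cf.\ \cite[\S3]{EV92}. Choose a divisor $A$ such that all $\ell A-\Sigma_a$ are very ample. Choose general members $H_{a1},H_{a2}\in|\ell A-\Sigma_a|$ and functions $g_{aj}\in L^*$ with divisor $\Sigma_a+H_{aj}-\ell A$. Let $S$ be the normalization of $S_0$ in the field generated by the $\ell$-th roots of the $g_{aj}$. No point of $\Sigma_a$ lies on both $H_{a1}$ and $H_{a2}$. So each branch of $S\to S_0$ is \'etale locally obtained by extracting $\ell$-th roots of the local equations of all $\Sigma_a$ and $H_{aj}$. Hence $S$ is smooth and has ramification index $\ell$ over each $\Sigma_a$. It follows that $u$ is unramified on $S_K$.

Each $H_{aj}$ dominates $B$, so its valuation extends to $L\Omega$ with ramification index prime to $\ell$. The class $\chi$ and the other functions $g_{a'j'}$ are unramified there. Hence $\chi$ and the $g_{aj}$ are linearly independent in $H^1(L\Omega)$. So $k(S)$ is regular over $L_0$, and $\chi$ is nonzero over $k(S)\otimes_{L_0}\Omega$. We replace $L$ by $k(S)$.

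\medskip
\noindent\textbf{Step 2.} Evaluation at two points.
\smallskip

Choose a dense open subset $S^\circ\subset S$ that is smooth over $B$ and to which $\chi$ extends. The inclusion $L_0\subset\Omega$ and its composition with $\sigma$ define two $\Omega$-points of $B$. Let $C_1$ and $C_2$ be the corresponding fibres of $S^\circ$. These are smooth connected curves over $\Omega$, and $\sigma$ induces an isomorphism of $S^\circ$-schemes between them. Hence the two maps $H^1(S^\circ)\to H^1(C_j)$ have the same kernel $N_0$, and $\chi\notin N_0$.

Let $F\supset\Omega$ be a perfect PAC field with a nonzero class $\chi_F\in H^1(F)$. Choose a homomorphism $\rho:H^1(S^\circ)/N_0\to H^1(F)$ with $\rho(\chi)=\chi_F$. By Lemma \ref{lem:twist}, there are points $P_j\in C_j(F)\subset S(F)$ with
$$
\psi(P_1)=\rho(\psi)=\psi(P_2)\qquad\text{for all }\psi\in H^1(S^\circ).
$$
By Proposition \ref{prop:surface}, $P_1-P_2$ is divisible by $\ell$ in $\CH_0(S_F)$. Since $u$ is unramified, evaluation of $u$ defines a homomorphism $\CH_0(S_{K_F})\to H^{i+1}(K_F)$, see \cite[\S2]{Mer08}. Thus $u(P_1)=u(P_2)$. These two values are $\chi_F\cup\beta$ and $\chi_F\cup\sigma\beta$, and so $\sigma\beta-\beta$ is tubular.
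\end{proof}

\subsection{Coinvariants of monodromy}

By a \emph{generic pencil} in a linear system $\CP$ over $k$, we mean a line $\lambda\subset\CP_{k'}$ that lies over the generic point of the Grassmannian, where $k'\supset k$ is algebraically closed. We write $k'(t)$ for its function field, and we put $\Omega:=\overline{k'(t)}$ and $\Gamma:=\Aut(\Omega/k'(t))$.

\begin{lemma}\label{lem:coinv}
Let $Z$ be a smooth projective $k$-variety of dimension $e\geq2$ and let $H$ be a sufficiently high power of an ample line bundle. Let $Y\subset Z_\Omega$ be the geometric generic member of a generic pencil in $|H|$. Then the coinvariants $H^e(Z_\Omega\setminus Y)_\Gamma$ vanish.
\end{lemma}

\begin{proof}
By Poincar\'e duality, we have to show that $M:=H^e_c(Z_\Omega\setminus Y)$ has no nonzero invariants. For large $H$, the pencil $\lambda$ is a Lefschetz pencil \cite[XVII]{SGA7}. Moreover, $\dim M\geq b_{e-1}(Y)-b_{e-1}(Z)\geq2$. Indeed, the Euler characteristic of $Y$ tends to infinity in absolute value, while its other Betti numbers are fixed by the weak Lefschetz theorem.

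Let $q$ be the projection from the complement of the universal hypersurface to $|H|$ and put $\mathcal M:=R^eq_!\Lambda$. This sheaf is locally constant on the complement $B$ of the dual variety $\Delta$. By Bertini's irreducibility theorem, $M^\Gamma=H^0(B,\mathcal M)$.

We have $R^iq_!\Lambda=0$ for $i<e$. The variety $q^{-1}(\lambda)$ is an $\mathbb A^1$-bundle over $Z_{k'}\setminus Z_0$, where $Z_0$ is the base locus. Therefore
$$
H^0(\lambda,\mathcal M)=H^e_c(q^{-1}(\lambda))=H^{e-2}_c(Z_{k'}\setminus Z_0)=0,
$$
where the vanishing holds by duality, because $Z_{k'}\setminus Z_0$ is a union of two affine open subsets. All points $s\in\lambda\cap\Delta$ lie over the generic point of the irreducible variety $\Delta$. So no nonzero element of $M^\Gamma$ extends over that generic point.

At such a point $s$, the vanishing cycles of the pencil are one-dimensional and lie in degree $e-1$ \cite[XV]{SGA7}. So the stalk $\mathcal M_s=H^e(Z,Y_s)$ is a subspace of $M$ of codimension at most one, and inertia acts trivially on it. By the previous paragraph, $M^\Gamma\cap\mathcal M_s=0$. If $M^\Gamma\neq0$, then such points $s$ exist and $M=M^\Gamma\oplus\mathcal M_s$ for each of them, with $\dim M^\Gamma=1$. All inertia groups then act trivially on $M$. As $\lambda$ is simply connected, we get $M=M^\Gamma$, which contradicts $\dim M\geq2$.
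\end{proof}

\subsection{Classes of top degree}

Let $X$ be smooth and projective of dimension $d\geq1$, let $D$ be an snc divisor and put $U:=X\setminus D$. Let $D^{(q)}$ be the disjoint union of the $q$-fold intersections of components of $D$, with $D^{(0)}=X$. Its components are the strata of $D$. We put
$$
H^d(U)^0:=\ker\big(H^d(U)\longrightarrow H^0(D^{(d)})\big),
$$
where the map is the iterated residue.

Let $Y$ be a smooth ample divisor such that $D+Y$ is snc. The Leray spectral sequence of $U\setminus Y\hookrightarrow X\setminus Y$ reads
$$
E_2^{p,q}=H^p(D^{(q)}\setminus Y)\Longrightarrow H^{p+q}(U\setminus Y).
$$
By Artin vanishing, $E_2^{p,q}=0$ for $p+q>d$. We get a filtration
$$
0=W_{-1}\subset W_0\subset\dots\subset W_d=H^d(U\setminus Y)
$$
such that $W_q/W_{q-1}$ is a quotient of $H^{d-q}(D^{(q)}\setminus Y)$. No differential hits the columns $p\leq1$, so
\begin{equation}\label{eq:graded}
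W_d/W_{d-1}=H^0(D^{(d)})\qquad\text{and}\qquad W_{d-1}/W_{d-2}=H^1(D^{(d-1)}\setminus Y).
\end{equation}
Both identifications are given by iterated residues.

\begin{theorem}\label{thm:tubular}
Every class in $H^d(U)^0$ is tubular.
\end{theorem}

\begin{proof}
We argue by induction on $d$, for all algebraically closed fields at once. Let $H$ be a sufficiently high power of an ample line bundle on $X$. In particular, every section of $H$ on a stratum extends to $X$.

\medskip
\noindent\textbf{Step 1.} If $Y$ is a geometric generic member of $|H|$, then $W_{d-2}$ consists of tubular classes.
\smallskip

There is nothing to prove for $d=1$. Let $d\geq2$. By Lemma \ref{lem:basic}, the claim does not depend on the algebraically closed field over which we view $Y$. So we may take $Y\subset X_\Omega$ to be the geometric generic member of a generic pencil. The filtration $W$ is stable under $\Gamma$. By Lemma \ref{lem:coinv}, applied to the strata of dimension at least two, the graded pieces of $W_{d-2}$ have trivial coinvariants. So $W_{d-2}$ is spanned by the classes $\sigma\beta-\beta$ with $\sigma\in\Gamma$ and $\beta\in W_{d-2}$.

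Such a class $\beta$ has trivial iterated residue along the curves in $D^{(d-1)}$. Up to sign, iterated residues do not depend on the order of the divisors. Hence $\partial_Y\beta$ lies in $H^{d-1}(Y\cap U)^0$, and so it is tubular by induction. Proposition \ref{prop:rigid}, applied over $k'$, shows that $\sigma\beta-\beta$ is tubular.

\medskip
\noindent\textbf{Step 2.} The one-dimensional strata.
\smallskip

Let $\alpha\in H^d(U)^0$. The Leray spectral sequence of $U\hookrightarrow X$ assigns to $\alpha$ a class $b_C\in H^1(C)$ for each component $C$ of $D^{(d-1)}$. For any $Y$ as above, $\alpha$ restricts to a class in $W_{d-1}$, and its image in $W_{d-1}/W_{d-2}$ is the restriction of $(b_C)_C$.

Let $\chi\in H^1(k(s))$ be the class of the variable $s$. For each $C$, let $T_C\to(C\times C)_{k(s)}$ be the torsor defined by the classes
$$
\mathrm{pr}_1^*\psi-\mathrm{pr}_2^*\psi-\langle b_C,\psi\rangle\chi,
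$$
where $\psi$ runs through a basis of $H^1(C)$. It is geometrically integral. So the function field $L_1$ of $\prod_CT_C$ is regular over $k(s)$. Over $L_1$ we have points $P_C,Q_C$ on $C$ that satisfy the hypothesis of \eqref{eq:curve}, and the tuple of all these points is generic over $k$.

Let $Y$ be the generic member of the system of divisors in $|H|$ that pass through all $P_C$ and $Q_C$. It is defined over a purely transcendental extension $L_2$ of $L_1$. We claim that $Y$ lies over the generic point of $|H|$. Indeed, the variety of divisors in $|H|$ with two marked points on each $C$, all of them distinct, is a projective bundle over the space of markings. So it is irreducible, and our $L_2$-point lies over its generic point. It dominates $|H|$, because a general divisor admits such a marking.

Let $F\supset L_2$ be a perfect PAC field over which $\chi$ is nonzero, and consider the filtration $W$ on $H^d((U\setminus Y)_{\bar F})$. By \eqref{eq:HS} and \eqref{eq:graded},
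$$
H^1(F,W_{d-1}/W_{d-2})=\bigoplus_CH^2(C_F\setminus Y).
$$
The image of $\chi\otimes\alpha\in H^1(F,W_{d-1})$ in this group vanishes by \eqref{eq:curve}, since $Y$ contains $P_C$ and $Q_C$. So $\chi\otimes\alpha$ comes from $H^1(F,W_{d-2})$. By Step 1 and Lemma \ref{lem:descent}, $\chi\cup\alpha=0$ in $H^{d+1}(F(X))$. Thus $\alpha$ is tubular.
\end{proof}

\section{Proof of the Hasse principle}\label{sec:proof}

In Sections \ref{subsec:top} and \ref{subsec:all}, $F$ is a perfect PAC field that contains the $\ell$-th roots of unity.

\subsection{Unramified cohomology}\label{subsec:top}

\begin{proposition}\label{prop:top}
If $X$ is a smooth projective $F$-variety of dimension $d\geq1$, then $H^{d+1}_{nr}(X)=0$.
\end{proposition}

\begin{proof}
Let $\alpha$ be an unramified class. By Gabber's theorem, we may assume that $\alpha$ is represented by a class on $U=X\setminus D$, where $D$ is snc. Replacing $F$ by $H^0(X,\mathcal O_X)$, we may assume that $X$ is geometrically integral.

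Let $C$ be a component of $D^{(d-1)}$. The field $H^0(C,\mathcal O_C)$ is PAC, so $C$ has a point $x_C$ with that residue field which is not a zero-dimensional stratum. By Bertini's theorem, there is a smooth ample divisor $Y$ through all $x_C$ such that $D+Y$ is snc. Put $Z:=Y\cap D^{(d-1)}$ and consider the filtration $W$ on $H^d((U\setminus Y)_{\bar F})$. By \eqref{eq:HS}, we may view $\alpha$ as a class in $H^1(F,W_d)$.

Since $\alpha$ is unramified, its iterated residues in $H^1(D^{(d)})$ and in $H^1(Z)$ vanish. By \eqref{eq:graded}, the first vanishing shows that $\alpha$ lifts to a class $\alpha'\in H^1(F,W_{d-1})$. Taking residues at $Z$ gives exact sequences
\begin{gather*}
0\longrightarrow H^d((U\setminus Y)_{\bar F})^0\longrightarrow W_{d-1}\longrightarrow R\longrightarrow0,\\
0\longrightarrow R\longrightarrow H^0(Z_{\bar F})\longrightarrow H^2(D^{(d-1)}_{\bar F})\longrightarrow0,
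\end{gather*}
where the superscript $0$ refers to the divisor $D+Y$. The points $x_C$ define a $G_F$-equivariant splitting of the second sequence. So $H^1(F,R)$ injects into $H^1(Z)$, and $\alpha'$ maps to zero in $H^1(F,R)$. It therefore lifts to $H^1(F,H^d((U\setminus Y)_{\bar F})^0)$. By Theorem \ref{thm:tubular} and Lemma \ref{lem:descent}, $\alpha$ vanishes at the generic point.
\end{proof}

\subsection{The remaining degrees}\label{subsec:all}

\begin{proposition}\label{prop:all}
For every smooth projective $F$-variety $X$, we have $\KH_a(X)=0$ for all $a\geq1$.
\end{proposition}

\begin{proof}
We argue by induction on $d=\dim X$. By Proposition \ref{prop:top}, we may assume that $1\leq a<d$.

Call a variety $V$ of dimension $e$ \emph{standard} if $V=\bar V\setminus(Y\cup D_1\cup\dots\cup D_m)$, where $\bar V$ is smooth and projective, $Y$ is smooth and ample, and $Y+\sum D_i$ is snc with prime $D_i$. If $m\geq1$, let $V'$ be obtained by omitting $D_m$ and put $V'':=V'\cap D_m$. Both are standard, and $V=V'\setminus V''$. Consider the property
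\begin{equation}\label{eq:star}
\KH_b(V)=0\ \text{ for }b\neq e,\quad\text{and}\quad H^{e+1}(V)\to\KH_e(V)\ \text{ is surjective.}
\end{equation}
Since $V'$ is affine, the residue map $H^{e+1}(V)\to H^e(V'')$ is surjective by \eqref{eq:HS}. So if $V''$ satisfies \eqref{eq:star}, then the localization sequence breaks into short exact sequences
\begin{equation}\label{eq:ses}
0\longrightarrow\KH_b(V')\longrightarrow\KH_b(V)\longrightarrow\KH_{b-1}(V'')\longrightarrow0.
\end{equation}

We claim that \eqref{eq:star} holds for all standard varieties of dimension $e<d$. This is clear for $e=0$. For $e=1$ it follows from \eqref{eq:KH0} and the Gysin sequence. Let $e\geq2$. If $m=0$, then $\KH_b(Y)\to\KH_b(\bar V)$ is an isomorphism for all $b$. Indeed, both sides vanish for $b\geq1$ by induction on $d$, and for $b=0$ we use \eqref{eq:KH0} and the connectedness of ample divisors. So $\KH_b(V)=0$ for all $b$. If $m\geq1$, then $V'$ and $V''$ satisfy \eqref{eq:star} by induction on $e$ and $m$. By \eqref{eq:ses} and the surjectivity of the residue map, so does $V$. This proves the claim.

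Now let $\xi\in\KH_a(X)$. Since $a<d$, it vanishes on a dense open subset. By Gabber's theorem and the formula $f_*f^*=\deg f$, we may assume that $\xi$ vanishes on the complement of an snc divisor $D$. Choose a smooth ample divisor $Y$ such that $D+Y$ is snc. Consider the restriction maps
$$
\KH_a(X)\longrightarrow\KH_a(X\setminus Y)\longrightarrow\KH_a(X\setminus(Y\cup D)).
$$
The first is injective because $\KH_a(Y)=0$. The second is injective by the claim and repeated use of \eqref{eq:ses}. Hence $\xi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:PAC}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (1). Let $F$ be the fixed field of a pro-$\ell$ Sylow subgroup of $G_k$. It contains the $\ell$-th roots of unity. A geometrically integral $F$-variety descends to a finite extension of $k$, so it has a closed point of degree prime to $\ell$. That degree is a power of $\ell$, and so $F$ is PAC. By Proposition \ref{prop:all} and a norm argument, (3) holds for $r=1$.

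We have $\cd_\ell k=\cd_\ell F\leq1$. So a point $x$ of dimension $a$ on a $k$-variety has $\cd_\ell\kappa(x)\leq a+1$. Together with the Bloch--Kato conjecture \cite{Voe11}, this shows that
$$
0\to H^{a+1}(\kappa(x),\mu_\ell^{\otimes a})\to H^{a+1}(\kappa(x),\mu_{\ell^{r+1}}^{\otimes a})\to H^{a+1}(\kappa(x),\mu_{\ell^r}^{\otimes a})\to0
$$
is exact. We obtain a short exact sequence of Kato complexes, and (3) follows by induction on $r$.

Item (3) implies (2), because $\KH_1(C,\Z/\ell)=\Br(C)[\ell]$.

Assume (2). Since finite fields satisfy (1), we may assume that $k$ is infinite. Taking $C=\CP^1_{k'}$ shows that $\Br(k')[\ell]=0$ for all finite $k'/k$, so $\cd_\ell k\leq1$. If $C$ is a smooth projective curve with a $k'$-point and with Jacobian $J$, then $\Br(C)\simeq\Br(k')\oplus H^1(k',J)$. So $H^1(k',J)$ has no $\ell$-torsion.

Any abelian variety $A$ over $k'$ is a quotient of such a Jacobian. The kernel of $J(\bar k)\to A(\bar k)$ is an extension of a finite group by a divisible group, so its second Galois cohomology has no $\ell$-torsion. Hence $H^1(k',A)$ has no $\ell$-torsion either.

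For any smooth projective geometrically connected curve over $k'$, the torsor $\Pic^1$ therefore has order prime to $\ell$. As $\Br(k')[\ell]=0$, the curve has a divisor of degree prime to $\ell$, and this divisor can be moved into any dense open subset. By Bertini's theorem, every geometrically integral variety of positive dimension contains a geometrically integral curve. This proves (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PAC}]
The groups in question are unchanged by purely inseparable extensions, so we may assume that $F$ is perfect. The first claim then follows from Theorem \ref{thm:main}. Let $\varepsilon$ be the map from the \'etale site to the Zariski site. By \cite{Voe11,GL01}, the motivic complex $\Z/n(d)$ is $\tau_{\leq d}R\varepsilon_*\mu_n^{\otimes d}$. Moreover, $R^q\varepsilon_*\mu_n^{\otimes d}$ vanishes on $X$ for $q>d+1$. This gives exact sequences
$$
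\KH_{j+2}(X,\Z/n)\to\CH^d(X,j;\Z/n)\to H^{2d-j}(X,\mu_n^{\otimes d})\to\KH_{j+1}(X,\Z/n),
$$
and the second claim follows from the first.
\end{proof}

\section{Applications}

\subsection{Proof of Theorem \ref{thm:rigidity}}

\begin{proof}
Let $T$ be a smooth $F$-variety. We first show that the map on Suslin homology
\begin{equation}\label{eq:suslin}
H^S_j(T,\Z/n)\longrightarrow H^S_j(T_{F'},\Z/n)
\end{equation}
is an isomorphism for all $j$. If $T$ is projective of dimension $e$, then $H^S_j(T,\Z/n)=\CH^e(T,j;\Z/n)$. The claim then follows from Corollary \ref{cor:PAC} and the Hochschild--Serre spectral sequence, since $G_{F'}=G_F$. After inverting the exponential characteristic, the motives of smooth projective varieties generate Voevodsky's category of effective geometric motives as a thick subcategory, see \cite{Bon11} and \cite[Chapter 5]{Kel17}. So \eqref{eq:suslin} is an isomorphism in general.

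Let $\mathcal F$ be a homotopy invariant presheaf with transfers on smooth $F$-schemes that is killed by $n$. Let $\mathcal F(F')$ be the colimit of the groups $\mathcal F(T)$, where $T$ runs through the spectra of smooth $F$-subalgebras of $F'$. We show that $\mathcal F(F)\to\mathcal F(F')$ is bijective.

The extension $F'/F$ is regular, so each $T$ has an $F$-point. This proves injectivity. For surjectivity, let $u\in\mathcal F(T)$ and let $t\in T(F')$ be the tautological point. Evaluation of $u$ factors through $H^S_0(T_{F'},\Z/n)$. By \eqref{eq:suslin}, $t$ has the same class as a zero-cycle $z$ defined over $F$. So $u(t)$ is the image of $u(z)\in\mathcal F(F)$.

We apply this to $\mathcal F(T)=H^i_{\rm Zar}(X\times T,\mathcal K)$, where $\mathcal K$ is a motivic complex of $\Z/n$-modules. The complexes $\mathcal K=\Z/n(m)$ give the claim for higher Chow groups, and hence for $\CH^i(X)/n$. The complex $\mathcal K=\tau_{\geq i-j}R\varepsilon_*\mu_n^{\otimes m}$ gives the claim for $H^i_{j,nr}(X,\mu_n^{\otimes m})$, which is isomorphic to $H^i_{\rm Zar}(X,\mathcal K)$ by \cite[Theorem 1.2]{AS24}.
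\end{proof}

\subsection{Proof of Theorem \ref{thm:product} and Corollary \ref{cor:griffiths}}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $L:=k(C_0)$ and let $F$ be a regular PAC extension of $L$. By Corollary \ref{cor:PAC}, the finitely many classes $\alpha\cup\chi\in H^{d+1}_{nr}(X_L,\Z/n)$ vanish over $F$. Hence there is a smooth geometrically integral $L$-variety $T$ such that they vanish on an open subset of $X_L\times_LT$ that surjects onto $T$.

Let $L'/L$ be the function field of the maximal abelian \'etale cover of $C_0$ of exponent $n$. The field $L$ is Hilbertian \cite[Chapter 13]{FJ08}, so $T$ has a closed point whose residue field is linearly disjoint from $L'$ over $L$. Let $C$ be the smooth projective curve with this function field. Then $H^1(C_0,\Z/n)$ injects into $H^1(C,\Z/n)$, and the classes $\alpha\cup\chi$ vanish over $k(X\times C)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:griffiths}]
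Apply Theorem \ref{thm:product} to the image of $H^2(S,\Z/n)$ in $H^2_{nr}(S,\Z/n)$ and to a curve $C_0$ of genus $r$. Put $X:=S\times C$, so that $H^3(X,\Z)=H^2(S,\Z)\otimes H^1(C,\Z)$. The subgroup
$$
M:=H^2(S,\Z/n)\otimes f^*H^1(C_0,\Z/n)\subset H^3(X,\Q/\Z)
$$
vanishes at the generic point, that is, it has coniveau one. The cohomology of $X$ is torsion-free. So by \cite[\S18]{MS83} and \cite[Theorem 1.6(2)]{Sch23}, the transcendental Abel--Jacobi map induces an isomorphism
$$
\Griff^2(X)_{\rm tors}\simeq N^1H^3(X,\Q/\Z)/N^1H^3(X,\Q).
$$

Let $h\in H^2(S,\Z)$ be the hyperplane class and put $T:=h^\perp\subset H^2(S,\Q)$. We claim that $N^1H^3(X,\Q)=h\otimes H^1(C,\Q)$. The argument is Deligne's \cite[\S7]{Del72}. The monodromy group of the family of smooth surfaces of the given degree is Zariski dense in $\mathrm O(T)$ \cite[4.4]{Del80}. As $S$ is very general, the Mumford--Tate group of $T$ contains $\mathrm{SO}(T)$, and so $T$ is irreducible. Since $h^{2,0}(S)\geq2$, the Lie algebra $\mathfrak{so}(T)$ has a component of type $(2,-2)$. Hence $T$ is not a summand of a tensor product of two effective polarizable Hodge structures of weight one. It follows that $T\otimes H^1(C,\Q)$ has no nonzero Hodge substructure of type $\{(2,1),(1,2)\}$. This proves the claim.

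The lattice $H^2(S,\Z)/\Z h$ is nonzero and torsion-free. By the claim, the image of $M$ in the above quotient is $(H^2(S,\Z)/\Z h)\otimes H^1(C_0,\Z/n)$. This group contains $(\Z/n)^r$.
\end{proof}

\end{document}
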